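# Absence of rigid vortex lines in the three-dimensional Villain model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boundary conditions can force a vortex line through a three-dimensional system of plane rotators. The question whether such a defect breaks translation invariance in infinite volume goes back to Fröhlich and Pfister. We prove that it does not for the Villain interaction at low temperature. If a Gibbs measure is invariant under a single non-zero translation, then its spin differences are invariant in law under all translations, and all vortex lines are finite. The proof combines a convexity estimate for the gas of small vortex loops, a bound on the length of the large ones, and a construction that glues a configuration to its translate.

**Contents.** 1. Introduction and main results. 2. Preliminaries on vortex lines. 3. Main argument. 4. Convexity estimate. 5. Length estimate. 6. Gluing estimate.

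## 1. Introduction and main results

The Villain model [22] on $\mathbb Z^3$ at inverse temperature $\beta$ has spins $\theta_x\in\mathbb R/2\pi\mathbb Z$ and formal weight

$$\prod_{e=xy}\ \sum_{m_e\in\mathbb Z}\exp\Big(-\frac\beta2(\theta_y-\theta_x+2\pi m_e)^2\Big),$$

where the product runs over nearest-neighbour edges. Gibbs measures are understood in the DLR sense. Retaining the summation variables gives the real edge field $\eta_e=\theta_y-\theta_x+2\pi m_e$. Its vorticity $q=d\eta/2\pi$ is a conserved integer current on the dual lattice. The connected components of $q$ are the *vortex lines*.

A line can be forced through the system by prescribing

$$\theta_x=\arg\big(x_1-\tfrac12+i(x_2-\tfrac12)\big)\qquad\text{outside }[-L,L]^2\times\mathbb Z .$$

The limit points as $L\to\infty$ are the *vortex states*. They are invariant under vertical translations. A rigid line would remain near the axis and break the horizontal translations. We show that this does not happen, for these or any other boundary conditions. Write $\tau_x$ for translation by $x$.

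**Theorem 1.1.** *There is $\beta_0<\infty$ such that the following holds for $\beta\ge\beta_0$. Let $\nu$ be a Gibbs measure with $\tau_u\nu=\nu$ for some $u\in\mathbb Z^3\setminus\{0\}$. Then the law of $\eta$ is invariant under all translations, and almost surely every vortex line is finite.*

If $\nu$ is also invariant under global rotations of the spins, it follows that $\nu$ itself is translation invariant. The theorem has a finite volume consequence that involves no symmetry assumption.

**Corollary 1.2.** *Let $\beta\ge\beta_0$ and $u,x\in\mathbb Z^3$ with $u\ne0$. Let $f$ be a bounded continuous local function of $\eta$, and let $\mathbb E^\omega_L$ denote expectation in $[-L,L]^3$ with boundary condition $\omega$. Then*

$$\lim_{n\to\infty}\limsup_{L\to\infty}\ \sup_\omega\Big|\frac1n\sum_{i=1}^n\mathbb E_L^\omega\big[f(\tau_{iu+x}\eta)-f(\tau_{iu}\eta)\big]\Big|=0 .$$

The proof is an entropy–energy argument with three ingredients:

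1. Small vortex loops can be summed out on all scales. The resulting Hamiltonian is nearly Gaussian, uniformly in the large lines and in the boundary condition.
2. Within distance $r$ of an axis, the remaining lines have length at most $(\log r)^{1-c}$ per unit length of the axis.
3. Translating these lines by one lattice unit inside a cube of size $r$ costs $o(\log r)$ in free energy. The choice of the cube provides entropy $\log r$.

Correlation inequalities describe the fully periodic states of the rotator model [14, 7]. Fröhlich and Pfister [7] also excluded interfaces. They then raised the question whether vortices can break translation invariance, and argued that this should be possible from dimension four on, where vortices are sheets. In dimension three the line is expected to be rough. To our knowledge, this had not been proved at any temperature in the ordered phase. The detailed low-temperature results of Fröhlich and Spencer [9] and of Dario and Wu [6] concern states without a forced vortex.

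The natural comparison is with the phase boundary of the planar Ising model. Gallavotti [11] proved its delocalisation at low temperature, Russo [17] treated states invariant in one direction, and Aizenman [2] and Higuchi [13] treated all states. Theorem 1.1 is a low-temperature analogue of Russo's theorem. The new difficulty is that the bulk is massless. Distant parts of a line interact through the Biot–Savart force, and the line polarises vortex loops of every size.

We do not obtain the full analogue of the Aizenman–Higuchi theorem. Without an axis along which to average, our length estimate loses a power of $\log r$, and the entropy no longer dominates. We also do not treat the cosine interaction or intermediate temperatures.

Several tools are borrowed. The entropy gain is in the spirit of Simon and Sokal [21], and the pairing of opposite deformations comes from Pfister [16]. Grouping charges by scale goes back to [8], and gaining convexity by partial integration to [5]. Exchanging clusters between two copies is a standard device, see [20]. Our linear estimates use the coupling of Funaki and Spohn [10], the approach of Naddaf and Spencer [15], and a perturbative regularity argument as in [6]. The energy comparisons are related to those for Ginzburg–Landau minimisers [18, 19]. They use the projection method of Hardt and Lin [12] and Lipschitz truncation [1]. The use of a gluing bound to compare Gibbs states goes back to [4].

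## 2. Preliminaries on vortex lines

We fix a small absolute constant $\delta>0$, then a large absolute constant $A$, and finally take $\beta_0$ large. The letter $C$ denotes absolute constants, independent of $\delta,A,\beta$. Constants $K$ may depend on $\delta$ and $A$. In Sections 3 and 6 they may depend on everything except the large parameter $r$.

### 2.1. Forms and the Gibbs property

We use forms on $\mathbb Z^3$, with exterior derivative $d$, adjoint $d^*$ and $\ell^2$ inner product. Translations act by $(\tau_x\xi)(y)=\xi(y+x)$. An edge or plaquette is located at its lowest vertex, so sets of sites also serve as sets of edges or plaquettes.

Distances refer to the supremum norm. We write $Q(x,R)$ for the cube of radius $R$ about $x$, $U[R]$ for the $R$-neighbourhood of $U$, and $\|\xi\|_U$ for the $\ell^2$ norm on $U$. The set of edges with an endpoint in $U$ is $E(U)$. The *mass* of an integer 2-form is $|q|(U)=\sum_{p\in U}|q_p|$, and $|q|$ is its total mass.

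A set is *$D$-connected* if it is connected by steps of length at most $D$. The *lines* of $q$ are its restrictions to the 1-connected components of its support. Each line is closed. By the discrete Poincaré lemma (see [9, 6]), a finite line $c$ has a *primitive* $X_c$ with values in $2\pi\mathbb Z$ such that

$$dX_c=2\pi c,\qquad \|X_c\|_\infty\le C|c|,\qquad \operatorname{supp}X_c\subset(\operatorname{supp}c)[\operatorname{diam}c+2].$$

We choose primitives compatibly with translations and with $c\mapsto-c$.

Let $\mathbb P$ be the joint law of $(\theta,\eta)$ under a Gibbs measure. The *exterior data* of a cube $\Lambda$ are the spins off $\Lambda$ and the field $\eta$ off $E(\Lambda)$. Let $\mathcal H_\Lambda$ be the group of 1-forms $\xi$ supported on $E(\Lambda)$ with $d\xi\in2\pi\mathbb Z$. Given the exterior data, $\eta$ lies in a coset of $\mathcal H_\Lambda$, with density proportional to $\exp(-\frac\beta2\|\eta\|^2_{E(\Lambda)})$ against Haar measure. If $q$ is also given, then $\eta=a+d\phi$ with $\phi\in\mathbb R^\Lambda$ Gaussian. We will use

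$$\mathbb E\big[e^{\beta(\xi,\eta)}\mid\text{exterior data}\big]=e^{\beta\|\xi\|^2/2}\quad(\xi\in\mathcal H_\Lambda),\qquad \mathbb P(|\eta_e|>t\mid\theta)\le Ce^{-t^2}. \tag{2.1}$$

### 2.2. The sieve

Set $\ell_1=\beta$, $\ell_{j+1}=\ell_j^A$ and $R_j=\ell_{j+1}^2$.

The sieve takes a vortex configuration, or a pair of them with masses added, and a *forbidden set* $F$. At stage $j=1,2,\dots$ it divides the remaining support into $D_j$-connected components. It removes each component that has mass at most $m_j$ and distance greater than $D_j$ from $F$. The parameters are

$$(m_j,D_j)=(\ell_j,\ell_{j+1})\ \text{ for one configuration},\qquad (m_j,D_j)=(\ell_j^5,\ell_{j+1}^{1/2})\ \text{ for a pair}.$$

Whatever remains when we stop is *frozen*. For one configuration and $F=\emptyset$, let $S_j=S_j(q)$ be the set of plaquettes remaining after stage $j$. The definition gives:

- **(S1)** The outcome at a plaquette after stage $j$ depends only on the configuration and $F$ within distance $R_j$.
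- **(S2)** If $x\in S_j$, then $|q|(S_j\cap Q(x,R_i))>\ell_i$ for every $i\le j$.

Put $d_j=\ell_{j+1}^{1/4}$. The $10d_j$-connected components of the set removed at stage $j$ are the *clusters* of level $j$. The *block* of such a cluster is its $d_j$-neighbourhood together with all maximal blocks of lower level that meet this neighbourhood.

By induction, a block of level $j$ lies within $2d_j$ of its cluster and has diameter at most $\ell_{j+1}^{1/3}$. Its distance from $F$ and from everything remaining after stage $j$ is at least $D_j/2$. Consequently:

- **(S3)** Blocks are nested or disjoint. If $x$ is frozen, every block meeting $Q(x,R)$ is contained in $Q(x,2R)$.

**Lemma 2.1.** *For a pair $(q^1,q^2)$, every plaquette remaining after stage $j$ is within distance $\ell_{j+1}^{2/3}$ of $F\cup S_j(q^1)\cup S_j(q^2)$.*

*Proof.* Use induction, starting with $S_0(q^i)=\operatorname{supp}q^i$. Suppose $x$ remains and is farther than $\ell_{j+1}^{2/3}$ from $F$. Then the remaining mass within distance $m_jD_j$ of $x$ exceeds $\ell_j^5$. By induction, all of this mass lies within $\ell_j^{2/3}$ of $S_{j-1}(q^1)\cup S_{j-1}(q^2)$.

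Off $S_{j-1}(q^i)$ we have $|q^i_p|\le\ell_j$. The two sets $S_{j-1}(q^i)$ therefore carry total mass at least $\ell_j^5/(C\ell_j^3)>2\ell_j$ in $Q(x,\ell_{j+1}^{2/3})$. One of them carries more than $\ell_j$ there. This mass is $\ell_{j+1}$-connected, so it survives stage $j$. ∎

## 3. Main argument

The first estimate holds for every Gibbs measure. It is proved in Section 5.

**Theorem 3.1 (Length estimate).** *There are constants $c_0>0$ and $I\in\mathbb N$ with the following property. Let $j\ge1$, $h=\ell_j^{1/2}$ and $\ell_{j+3}\le L\le e^h$. Given the exterior data of $Q(x_0,L)$, the following statements hold with probability at least $1-2e^{-h}$.*

*(a) If $x\in Q(x_0,\sqrt L)$ and $R_j\le R\le\sqrt L$, then $|q|(S_j\cap Q(x,R))\le R^{11/10}$.*

*(b) Every point of $S_j\cap Q(x_0,\sqrt L)$ is within distance $\ell_{j+2}/2$ of a line of diameter greater than $R_j$.*

*(c) Suppose $r$ is large, $R_j\le e^{\sqrt{\log r}}$ and $r^I\le\sqrt L$. Every segment $\Gamma$ of length $r^I$ starting at $x_0$ satisfies*

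$$|q|(S_j\cap\Gamma[r])\le r^I(\log r)^{1-c_0}.$$

From now on, $\tau$ is translation by one of the three coordinate vectors. A *tube* is a neighbourhood $\mathcal T$ of $\mathbb Ru$ of fixed radius. The next estimate is proved in Section 6.

**Theorem 3.2 (Gluing estimate).** *Let $\nu$ be a $\tau_u$-invariant Gibbs measure and $\mathcal T$ a tube. There is $c>0$ such that, for all large $r$, at least half of the integers $\rho\in[r,2r]$ have the following property.*

*Let $\mathcal A,\mathcal B$ be events of vortex configurations with $\mathbb P(\mathcal A)\ge3/4$. Suppose $\mathcal B$ contains every $\hat q$ that satisfies, for some $q\in\mathcal A$,*

$$\hat q=\tau q\ \text{ on }\mathcal T\cap Q(0,\rho-\log r),\qquad \hat q=q\ \text{ on }\mathcal T\setminus Q(0,\rho+\log r). \tag{3.1}$$

*Then $\mathbb P(\mathcal B)\ge\exp(-(\log r)^{1-c})$.*

We also need to recover the field from its vorticity.

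**Lemma 3.3.** *Under a Gibbs measure, the law of $q$ determines the law of $\eta$.*

*Proof.* Let $m$ be the indicator of $R^2$ parallel edges crossing an $R\times R$ square. Let $\xi$ be the projection of $2\pi m$ orthogonal to gradients of functions supported in a large cube. As the cube grows,

$$\|\xi\|^2\to4\pi^2(dm,(-\Delta)^{-1}dm)\le CR\log R.$$

By (2.1), $\mathbb E|(\xi,\eta)|\le CR\log R$. The variable $(2\pi m-\xi,\eta)$ is centred Gaussian with variance at most $CR^2$. Thus the average of $\eta$ over these edges has $L^1$ norm at most $C\log R/R$, uniformly in the position of the square.

Let $g$ be a finitely supported 1-form and $p_t$ the $t$-step lazy random walk kernel. For fixed $R$, averaging $p_t$ over such a square changes it by $o(1)$ in $\ell^1$. Hence $(p_t*g,\eta)\to0$ in $L^1$. Moreover, $g-p_t*g=(dd^*+d^*d)g_t$ with $g_t$ finitely supported, so

$$(g,\eta)=(dd^*g_t,\eta)+2\pi(dg_t,q)+(p_t*g,\eta).$$

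The first term is centred Gaussian with variance $\|dd^*g_t\|^2/\beta$ and is independent of $q$. The law of $q$ therefore determines the law of $(g,\eta)$. ∎

*Proof of Theorem 1.1.* Events invariant under $\tau_u$ agree almost surely with tail events. The ergodic components of $\nu$ are therefore Gibbs measures, and we may assume that $\nu$ is ergodic. So is $\mathbb P$, since the $\eta_e$ are independent given $\theta$.

Suppose $q$ and $\tau q$ have different laws. Then there are a bounded local function $f$ and $\varepsilon>0$ with

$$\mathbb Ef(\tau q)>\varepsilon,\qquad\mathbb Ef(q)<-\varepsilon .$$

Choose a tube containing the supports of all $f_i=f\circ\tau_{iu}$. Let $t(q)$ be the first maximiser of $t\mapsto\sum_{0\le i<t}f_i(q)$ on $\{0,\dots,3r\}$.

For $\rho\in[r,2r]$, put $i_\rho=\lfloor\rho/|u|\rfloor$. Let $\mathcal A_\rho$ be the event that, for all $t\ge\log r$,

$$\sum_{i_\rho-t\le i<i_\rho}f_i(\tau q)\ge\varepsilon t,\qquad \sum_{i_\rho\le i<i_\rho+t}f_i(q)\le-\varepsilon t .$$

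Its probability does not depend on $\rho$ and tends to one by the ergodic theorem. If $q\in\mathcal A_\rho$ and (3.1) holds, then $|t(\hat q)-i_\rho|\le K\log r$. Theorem 3.2 gives

$$\frac r2\,e^{-(\log r)^{1-c}}\le\sum_{\rho=r}^{2r}\mathbb P\big(|t(q)-i_\rho|\le K\log r\big)\le K'\log r ,$$

which is false for large $r$. Hence the law of $q$ is translation invariant. Lemma 3.3, applied to $\nu$ and $\tau\nu$, gives the same for $\eta$.

An infinite line is contained in every $S_j$. By Theorem 3.1(a), the expected fraction of sites of $Q(0,R_j)$ on infinite lines tends to zero as $j\to\infty$. By translation invariance there are no such lines. ∎

*Proof of Corollary 1.2.* Take sequences along which the assertion fails. Pass to subsequential limits, first in $L$ and then in $n$, of the averaged translates of the finite volume measures. The result is a $\tau_u$-invariant Gibbs measure with $\mathbb Ef(\tau_x\eta)\ne\mathbb Ef(\eta)$. This contradicts Theorem 1.1. ∎

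## 4. Convexity estimate

In this section, forms take values in $\mathbb R$ or $\mathbb R^2$.

### 4.1. Linear estimates

A *stationary* process is a square integrable function of a family of two-sided Brownian motions that commutes with time shifts. We write $\mathsf E$ for its expectation and $[\![\xi]\!]_U^2=\mathsf E\|\xi\|_U^2$. A stationary process with stationary derivative satisfies $\mathsf E\dot\psi=0$ and $\mathsf E(\psi\cdot\dot\psi)=0$.

**Lemma 4.1.** *Let $R\ge10$ and $Q=Q(x,2R+1)$. Suppose $\psi,f$ are stationary and $\pm\dot\psi+d^*d\psi=d^*f$ in $Q(x,2R)$. For $U\subset Q(x,R)$,*

$$[\![d\psi]\!]_U^2\le C[\![f]\!]_Q^2+C|U|\min\Big\{R^{-3}[\![d\psi]\!]_Q^2,\ R^{-2}\max_Q\mathsf E|\psi|^2\Big\}.$$

*Proof.* Let $\psi_1$ be the stationary solution with zero boundary values. Testing the equation with $\psi_1$ gives $[\![d\psi_1]\!]\le[\![f]\!]_Q$. The difference $\psi_2=\psi-\psi_1$ solves the homogeneous equation, so

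$$\Delta\mathsf E|\psi_2|^2(y)=\sum_{y'\sim y}\mathsf E|\psi_2(y')-\psi_2(y)|^2 .$$

The maximum principle and summation against a smooth cutoff give

$$[\![d\psi_2]\!]^2_{Q(x,3R/2)}\le CR\max_Q\mathsf E|\psi|^2.$$

Each lattice derivative of $\psi_2$ also solves the homogeneous equation, so its mean square is subharmonic. The mean value inequality gives both bounds. ∎

**Lemma 4.2.** *Let $B$ be a stationary operator of norm at most $\delta$ that acts separately on disjoint blocks and vanishes off them. Suppose that, for all $t\ge\varrho\ge1$, every block meeting $Q(x,t)$ lies in $Q(x,2t)$. If $R\ge\varrho$ and $\pm\dot\psi+d^*(1+B)d\psi=0$ in $Q(x,R)$, then*

$$[\![d\psi]\!]_{Q(x,\varrho)}\le C(\varrho/R)^{7/5}[\![d\psi]\!]_{Q(x,R)} .$$

*Proof.* Put $e(t)=[\![d\psi]\!]^2_{Q(x,t)}$. Lemma 4.1 with $f=-B\,d\psi$ gives $e(\vartheta t)\le C(\vartheta^3+\delta^2)e(5t)$ whenever $\vartheta t\ge\varrho$ and $5t\le R$. Choose $\vartheta$, and then $\delta$, so that the coefficient is at most $(\vartheta/5)^{14/5}$. Iterate. ∎

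A form is *closed on a block* $V$ if its curl vanishes on every plaquette with all vertices in $V$. Consider a Hamiltonian

$$H=\tfrac12\|\cdot\|^2+W,\qquad W=\sum_VW_V,$$

where the blocks are disjoint and $W_V$ is a smooth function of the edges inside $V$, with bounded derivatives. We call $H$ *admissible* if

$$\|D^2W_V(\zeta)\xi\|\le\delta\|\xi\|_V\qquad\text{for every $\zeta$ and every $\xi$ closed on }V. \tag{4.1}$$

Here the norm on a block is taken over the edges inside it. For a finite set $\Lambda$, let

$$e^{-\beta\Phi(a)}=\int_{\mathbb R^\Lambda}e^{-\beta H(a+d\phi)}\,d\phi .$$

Gradients are closed, so the integrand is strongly log-concave. Its Langevin equation has a unique stationary solution $\zeta=a+d\phi$, and $\nabla\Phi(a)=\mathsf E\nabla H(\zeta)$.

Differentiate this solution in a direction $\xi$ that is closed on every block. We obtain

$$D^2\Phi(a)\xi=\mathsf E(1+B)Z,\qquad Z=\xi+d\psi,\qquad \dot\psi+d^*(1+B)Z=0\ \text{ in }\Lambda. \tag{4.2}$$

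Here $\psi=0$ off $\Lambda$. The operator $B$ is $D^2W(\zeta)$ composed, on each block, with the projection onto closed forms. Thus $\|B\|\le\delta$. Stationarity gives

$$\mathsf E(d\psi,(1+B)Z)=0,\qquad[\![Z]\!]\le2\|\xi\| . \tag{4.3}$$

### 4.2. Summing out the clusters

Run the sieve for finitely many stages, with $\Lambda^c\subset F$. Let $g$ be multiplication by $-1$ for one configuration, and exchange of the two components for a pair. For each cluster $c$, let $X_c$ be the sum of the primitives of its lines, each placed in the component to which it belongs. Define

$$e^{-\beta\Phi(a)}=\sum_{(\sigma_c)}\int\exp\Big(-\frac\beta2\Big\|a+\sum_cg^{\sigma_c}X_c+d\phi\Big\|^2_{E(\Lambda)}\Big)d\phi,\qquad\sigma_c\in\{0,1\}. \tag{4.4}$$

**Proposition 4.3.** *There is an admissible $g$-invariant Hamiltonian $H$, whose blocks are the maximal blocks of the sieve, such that $e^{-\beta\Phi(a)}=\int e^{-\beta H(a+d\phi)}d\phi$ for every $a$.*

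*Proof.* The interior of a block $V$ consists of the sites all of whose neighbours lie in $V$. Define

$$e^{-\beta W_V(\zeta)}=\frac{\sum_\sigma\int\exp\big(-\frac\beta2\|\zeta+\sum_{c\subset V}g^{\sigma_c}X_c+d\phi\|_V^2\big)\,d\phi}{\int\exp\big(-\frac\beta2\|\zeta+d\phi\|_V^2\big)\,d\phi},$$

where both integrals are over the interior. This function is invariant under $g$ and under addition of interior gradients. Fubini's theorem gives the representation of $\Phi$. The right-hand side is a finite sum of exponentials of affine functions, so $W_V$ has bounded derivatives.

We prove by induction that, for a block of level $j$ and $\xi$ closed on it, the vector $y=D^2W_V\,\xi$ satisfies

$$\|y\|^2\le\delta_j^2(\xi,\xi+y),\qquad\delta_j=2\sum_{i\le j}\ell_i^{-1}. \tag{4.5}$$

This implies (4.1) for large $\beta$. Condition (4.5) says that $y$ lies in the ball with centre $\frac12\delta_j^2\xi$ and radius $\delta_j(1+\delta_j^2/4)^{1/2}\|\xi\|$. It is therefore preserved by convex combinations. Adding a vector of norm at most $\|\xi\|/\ell_j$ changes it from level $j-1$ to at worst level $j$.

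Let $\Phi'$ be the free energy of $V$ with only its lower-level clusters summed out. Let $\Pi$ project orthogonally to interior gradients. Formula (4.2) applies to $\Phi'$ by induction. Since $\mathsf E(1+B)Z$ lies in the range of $\Pi$,

$$y':=D^2\Phi'\,\xi-\Pi\xi=\Pi\,\mathsf E BZ .$$

The form $Z$ is closed on $V$. The induction hypothesis and (4.3) give

$$\|y'\|^2\le\delta_{j-1}^2\mathsf E(Z,(1+B)Z)=\delta_{j-1}^2(\xi,\Pi\xi+y')\le\delta_{j-1}^2(\xi,\xi+y').$$

It remains to sum over the two values $X,gX$ of the level $j$ cluster. Put $T(\zeta)=\Phi'(\zeta+X)-\Phi'(\zeta+gX)$. Then $y$ is a convex combination of two vectors of the form $y'$, plus a variance term of norm at most

$$\beta\|\nabla T\|\,|(\nabla T,\xi)| .$$

The form $Y=X-gX$ is closed on all lower blocks. Interpolating between $gX$ and $X$ in (4.2) gives $\|\nabla T\|\le C\|Y\|\le\ell_j^C$.

Furthermore, $Y$ is supported in at most $\ell_j^5$ cubes of radius $\ell_j^6$ centred on the cluster. In the concentric cubes of radius $d_j$, the form $\xi$ is a gradient. Lemma 4.2 applies to $Z$ there, so

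$$|(\nabla T,\xi)|\le\sup|\mathsf E(Y,(1+B)Z)|\le\ell_j^Cd_j^{-7/5}\|\xi\|,$$

where the supremum is over the interpolation. The variance term is at most $\beta\ell_j^Cd_j^{-7/5}\|\xi\|$. For large $A$ this is at most $\|\xi\|/\ell_j$, which proves (4.5). ∎

**Corollary 4.4.** *Let $b,b'$ be closed on every block. Suppose $b$ is supported in $Q(x,\varrho)$, where $x$ is frozen and $\varrho\ge1$.*

*(a) If $b'$ vanishes on $Q(x,3R)\subset\Lambda$, then*

$$|D^2\Phi[b,b']|\le C\varrho^3\|b\|\,\|b'\|\,R^{-7/5}.$$

*(b) Suppose $b'$ is supported in $Q(x',\varrho')$, where $x'$ is frozen and $\varrho'\ge1$. If the cubes of radius $|x-x'|/4$ about $x$ and $x'$ lie in $\Lambda$, then*

$$|D^2\Phi[b,b']|\le C\,\varrho^3\|b\|\ \varrho'^3\|b'\|\ (1+|x-x'|)^{-14/5}.$$

*Both bounds are uniform in $a$.*

*Proof.* By (4.3), we may assume that $R\ge10\varrho$ in (a), and that $R:=|x-x'|/4\ge10(\varrho+\varrho')$ in (b). Let

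$$G=d\big(\partial_t+d^*(1+B)d\big)^{-1}d^*$$

act on stationary forms, with zero boundary values off $\Lambda$. It has norm at most 2. Its adjoint has the same form with $-\partial_t$ and $B^*$. By (4.2) and (S3),

$$D^2\Phi[b,b']=-\mathsf E\big((1+B^*)b,\ G(1+B)b'\big).$$

Lemma 4.2 at $x$ gives (a). For (b), it gives

$$|D^2\Phi[b,b']|\le C\|b\|(\varrho/R)^{7/5}[\![G(1+B)b']\!]_{Q(x,R)} .$$

Estimate the last norm by duality against stationary $f$ supported in $Q(x,R)$. Lemma 4.2, applied to $G^*f$ at $x'$, bounds it by $C(\varrho'/R)^{7/5}\|b'\|$. ∎

## 5. Length estimate

This section proves Theorem 3.1. Fix the exterior data of $\Lambda=Q(x_0,L)$ and run the sieve through stage $j$ with $F=\Lambda^c$. Let $k$ be the frozen part of $q$. By (S1), $k=q\mathbf 1_{S_j}$ in $Q(x_0,L/2)$, where all comparisons below take place. We write $U^+=U[3R_j]$.

### 5.1. The mean field

Let $\mathcal F$ be generated by the exterior data, $k$, and the clusters up to their individual signs. The sieve does not depend on these signs. The conditional partition function is therefore (4.4), where $a=\eta-\sum_cX_c$ for any configuration in the atom. In particular,

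$$J:=\mathbb E[\eta\mid\mathcal F]=\nabla\Phi(a).$$

Drive the stationary Langevin processes $\zeta=a+d\phi$ and $\zeta'=-a+d\phi'$ with the same noise. Since $H$ is even, $\zeta'$ has the law of $-\zeta$. Put

$$w=\tfrac12(\zeta-\zeta'),\qquad\bar\zeta=\mathsf E\zeta=\mathsf Ew,\qquad\mathcal E(U)=[\![w]\!]_U^2 .$$

We have $dw=2\pi k$, so $w$ is closed on all blocks. Hence $\nabla W(\zeta)-\nabla W(\zeta')=2Bw$ for a block operator $B$ of norm at most $\delta$. Since $k$ is integer valued,

$$\|\bar\zeta\|_U^2\le\mathcal E(U),\qquad\|J-\bar\zeta\|_U^2\le\delta^2\mathcal E(U^+),\qquad|k|(U)\le\|k\|_U^2\le C\mathcal E(U[1]). \tag{5.1}$$

Write $w-\bar\zeta=d\psi$. Then $\dot\psi+d^*d\psi=-d^*(Bw-\mathsf EBw)$. The Brascamp–Lieb inequality [3] bounds the covariance of $\phi$ by $(\beta(1-\delta))^{-1}$ times the Dirichlet Green function. Thus $\mathsf E|\psi(x)|^2\le C$. For $R\ge10R_j$ and $U\subset Q(x,R)$, Lemma 4.1 gives

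$$\mathcal E(U)\le\|\bar\zeta\|_U^2+C\delta\,\mathcal E(Q(x,3R))+C|U|\min\{R^{-3}\mathcal E(Q(x,3R)),\,R^{-2}\}. \tag{5.2}$$

By (S2) and (5.1), we also have

$$\mathcal E(Q(x,2R_j))\ge\ell_j/C\ge h/\delta\qquad(x\in S_j). \tag{5.3}$$

The next lemma says that $\bar\zeta$ nearly minimises the energy.

**Lemma 5.1.** *With probability at least $1-2e^{-h}$, we have $\mathcal E(\Lambda)\le L^{10}$ and the following holds. Let $U\subset Q(x_0,L/4)$ lie in a cube of radius $R\ge2$. Suppose*

$$d\xi=2\pi(k\mathbf 1_P-k'),$$

*where $\xi$, the integer form $k'$ and the set of plaquettes $P$ are supported in $U$. Then*

$$(\xi,\bar\zeta)\le(\tfrac12+\delta)\|\xi\|^2+C\delta\,\mathcal E(U^+)+Ch+C\beta^{-1}|k'|\log R . \tag{5.4}$$

*Proof.* By (2.1), $|\eta|\le L$ on $E(\Lambda)$ except with probability $e^{-h}$. In that case $a$ can be chosen with $|a|\le2L$. As in (4.3), $[\![w]\!]\le2\|a\|$, which gives the first assertion.

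We use a fixed prefix-free code for integer forms written as differences $k''-k'$. Describe $k'$ by a containing cube and a list of its signed unit charges. This takes length at most $Ch+C|k'|\log R$.

Describe $k''$ by first listing the cells of mesh $R_j$ that it meets. Inside these, list the cells of mesh $R_{j-1}$, and continue down to mesh $R_1$. Finally list its signed unit charges. If $k''=k\mathbf 1_P$ and $m=|k|(U[R_j])$, then by (S2) it meets at most $Cm/\ell_i$ cells of mesh $R_i$. Its description has length at most

$$Cm\Big(\log R_1+\sum_{i<j}\frac{\log R_{i+1}}{\ell_i}+\frac{\log L}{\ell_j}\Big)\le Km\log\beta\le\beta\delta\,\mathcal E(U^+).$$

Let $\lambda(d\xi)$ be the length of the shortest description of $d\xi/2\pi$. Kraft's inequality gives $\sum e^{-\lambda}\le1$.

For each curl, take its representative $\xi\in\mathcal H_\Lambda$ of least norm. By (2.1) and Jensen's inequality, $\mathbb E\exp(\beta(\xi,J)-\frac\beta2\|\xi\|^2)\le1$. A union bound shows that, except with probability $e^{-h}$,

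$$(\xi,J)\le\tfrac12\|\xi\|^2+\beta^{-1}(\lambda(d\xi)+h)$$

for all these representatives. Since $J$ is orthogonal to gradients, the inequality extends to all $\xi\in\mathcal H_\Lambda$. Now use (5.1). ∎

For the rest of the section we work on this event. As $d\bar\zeta\in2\pi\mathbb Z$, there is a map $z$ into the unit circle with $z_y/z_x=e^{i\bar\zeta_{xy}}$.

**Lemma 5.2.** *Let $V$ lie in a cube of radius $R$. Let $v$ take values in the unit disc and agree with $z$ off $V$. Let $E'$ consist of the edges outside $E(V)$ that share a plaquette with an edge of $E(V)$. Then*

$$\|\bar\zeta\|_{E(V)}^2\le C\sum_{E(V)}|dv|^2\Big(\log\frac4{|dv|}+\frac{\log R}\beta\Big)+\frac{C\log R}\beta\sum_{E'}\bar\zeta^2\,\mathbf 1_{|\bar\zeta|\ge1}+C\delta\,\mathcal E(V[2]^+)+Ch .$$

*Proof.* For $|o|\le1/2$, project $v$ onto the unit circle along rays from $o$. Let $\zeta^*$ be the principal angle increment of the projected map on $E(V)$, and put $\zeta^*=\bar\zeta$ elsewhere. On an edge $e=xy\in E(V)$,

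$$|\zeta^*_e|\le C\min\{1,\ |dv_e|/|v_x-o|\}.$$

For uniform $o$, the mean of $(\zeta_e^*)^2$ is at most $C|dv_e|^2\log(4/|dv_e|)$. The probability that $|\zeta^*_e|\ge1$ is at most $C|dv_e|^2$.

Apply (5.4) to $\xi=\bar\zeta-\zeta^*$. Here $P$ is the set of plaquettes touching $E(V)$ and $2\pi k'=\mathbf 1_Pd\zeta^*$. A plaquette with $k'_p\ne0$ has an edge with $|\zeta_e^*|\ge\pi/2$, so

$$|k'_p|\le C\sum_{e\in p}(\zeta_e^*)^2\mathbf 1_{|\zeta_e^*|\ge1}.$$

Use $2(\xi,\bar\zeta)-\|\xi\|^2=\|\bar\zeta\|^2_{E(V)}-\|\zeta^*\|^2_{E(V)}$ and average over $o$. ∎

### 5.2. Proof of Theorem 3.1(a)

Let $\Gamma$ be a segment of length $N\ge0$. Let $Y(\rho)$ be the value of $\mathcal E$ on its Euclidean $\rho$-neighbourhood. Take $\rho\ge10R_j$ and $10/\rho\le\varepsilon\le1/10$.

Between radii $\rho$ and $2\rho$, choose a shell of width $\varepsilon\rho$ whose 2-neighbourhood carries energy at most $C\varepsilon(Y(10\rho)-Y(\rho))$. Let $\chi$ increase linearly from 0 to 1 across this shell, and put $v=1+\chi(z-1)$. Then $dv=0$ on the inner side of the shell, and $|dv|\le|\bar\zeta|+C/(\varepsilon\rho)$ on it. Lemma 5.2, followed by (5.2) on cubes along $\Gamma$, gives

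$$Y(\rho)\le C\delta\,Y(10\rho)+C\log(N+\rho)\Big(\varepsilon\big(Y(10\rho)-Y(\rho)\big)+\frac{N+\rho}\varepsilon\Big). \tag{5.5}$$

For $N=0$ and $\varepsilon=\delta/\log\rho$, this implies

$$Y(\rho)\le10^{-30}Y(10\rho)+K\rho\log^2\rho .$$

Iterate up to scale $L/1000$ and use $\mathcal E(\Lambda)\le L^{10}$. For $x\in Q(x_0,\sqrt L)$ we obtain

$$\mathcal E(Q(x,R))\le KR\log^2R,\qquad R_j\le R\le10\sqrt L . \tag{5.6}$$

Together with (5.1), this proves (a). ∎

### 5.3. Proof of Theorem 3.1(b)

Put $m=R_j$. Suppose $x\in S_j$ and all lines within distance $\ell_{j+2}/2$ of $x$ have diameter at most $m$. Let $m^{C_0}\le R\le\ell_{j+2}/10$, where $C_0$ is a large absolute constant, and set $E=\mathcal E(Q(x,3R))$.

Choose $Q=Q(x,\rho)$ with $\rho\in[R,2R]$ such that the energy within distance $4\sqrt R$ of $\partial Q$ is at most $CR^{-1/2}E$. Let $X_1$ be the sum of the primitives of the lines of $k$ that meet $Q(x,\rho-2\sqrt R)$. Let $X_2$ be the corresponding sum over the other lines of $k$ that meet $Q[2]$. By (5.1),

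$$\|X_1\|_{\ell^1}+\|X_1\|^2\le m^CE,\qquad\|X_2\|^2\le m^CR^{-1/2}E .$$

Let $\Pi$ project forms on $E(Q)$ orthogonally to gradients of functions supported in $Q$. On $E(Q)$, decompose

$$\bar\zeta=\xi+\Pi X_2+\zeta_0,\qquad\xi=\bar\zeta-\Pi(\bar\zeta-X_1),\qquad\zeta_0=\Pi(\bar\zeta-X_1-X_2).$$

The form $\xi$ equals $X_1$ plus such a gradient. The form $\zeta_0$ is the gradient of a harmonic function and has norm at most $m^C\sqrt E$. On the support of $X_1$, the mean value inequality gives $|\zeta_0|\le m^CR^{-3/4}\sqrt E$. Using (5.6), we find

$$|(\xi,\bar\zeta-\xi)|=|(X_1,\Pi X_2+\zeta_0)|\le m^C\big(R^{-1/4}E+R^{-3/4}E^{3/2}\big)\le\delta E .$$

Now (5.4) with $k'=0$, together with (5.3), gives $\|\xi\|^2\le C\delta E$. Consequently $\|\zeta_0\|^2\le CE$. Harmonicity and (5.2) imply

$$\mathcal E(Q(x,\vartheta R))\le C(\vartheta^3+\delta)E\le(\vartheta/3)^2E$$

for suitable absolute $\vartheta$ and $\delta$. Iterating and using (5.6) at the largest scale,

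$$\mathcal E(Q(x,2m))\le Km^C\ell_{j+2}^{-1}\log^2\ell_{j+2}.$$

Since $\ell_{j+2}=m^{A/2}$, the right-hand side is less than one. This contradicts (5.3). ∎

### 5.4. Proof of Theorem 3.1(c)

We first bound the energy per unit length by slightly more than $\log r$. We then show that only a small fraction of it lies on the lines themselves.

Take $N=r^I$ and put $y_i=Y(r^i)/(N\log r)$ for $2\le i\le I-1$. By (5.6), $y_i\le K\log r$. Among the radii $\rho=10^nr^i\le r^{i+1}/10$, one satisfies $Y(10\rho)-Y(\rho)\le CNy_{i+1}$. Apply (5.5) there with $\varepsilon=\frac1{10}(1+y_{i+1})^{-1/2}$ and absorb $C\delta Y(\rho)$. This gives $y_i\le K(1+\sqrt{y_{i+1}})$. Hence

$$Y(r^2)\le KN(\log r)^{1+2^{3-I}}. \tag{5.7}$$

**Lemma 5.3.** *Let $\gamma=e^{-1/\delta}$, $x\in S_j\cap\Gamma[r]$, $R\le r$ and $T=R^\gamma\ge R_j$. Then*

$$\mathcal E(S_j[T]\cap Q(x,R))\le C\delta\,\mathcal E(Q(x,5R)).$$

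*Proof.* Write $E=\mathcal E(Q(x,5R))$. Let $g(y)=\sum_{e\ni y}|\bar\zeta_e|$ on $Q(x,4R)$, and $g=0$ elsewhere. Let $O_t$ be the set where the Hardy–Littlewood maximal function of $g$ exceeds $1/t$. The maximal theorem gives

$$\sum_{t\text{ dyadic}}t^{-2}|O_t|\le CE .$$

The sum of $1/\log t$ over dyadic $t\in[T^2,R^{1/4}]$ is at least $1/\delta$. We can therefore fix such a $t$ with

$$t^{-2}|O_t|\log t\le C\delta E . \tag{5.8}$$

The pointwise Poincaré inequality shows that $z$ is $C/t$-Lipschitz on $Q(x,3R)\setminus O_t$. Extend this restriction to a $C/t$-Lipschitz map $\tilde z$ into the disc. Choose $\rho\in[R+2,2R]$ such that the 3-neighbourhood of $\partial Q(x,\rho)$ contains at most $C|O_t|/R$ points of $O_t$ and energy at most $CE/R$.

Apply Lemma 5.2 with $V=O_t\cap Q(x,\rho)$ and $v=\tilde z$ on $V$. On $E(V)$ we have $|dv|\le C/t$, except on at most $C|O_t|/R$ boundary edges. Edges of $E'$ with $|\bar\zeta|\ge1$ have both endpoints in $O_t$, so they occur only in the same boundary layer. For large $\beta$ we have $\beta^{-1}\log R\le\log t$. Thus (5.8) and (5.3) give

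$$\|\bar\zeta\|^2_{E(V)}\le C\delta E .$$

Let $U=S_j[T]\cap Q(x,R)$. By (5.1), $|U|\le CT^3E$. On the edges of $U$ outside $E(V)$ we have $|\bar\zeta|\le T^{-2}$. Hence $\|\bar\zeta\|_U^2\le C\delta E$. Finally, $|U|\le\delta R^3$ by (5.6), and (5.2) concludes the proof. ∎

Put $S=S_j\cap\Gamma[r]$. Sum the lemma over a maximal $R/2$-separated subset of $S$. The cubes have bounded overlap, so

$$\mathcal E(S[R^\gamma])\le\tfrac12\,\mathcal E(S[R^2]).$$

Start at radius $r$. Since $R_j\le e^{\sqrt{\log r}}$, this inequality can be iterated at least $\frac{\log\log r}{2\log(2/\gamma)}-1$ times. For some $c_0=c_0(\delta)>0$, we conclude that

$$|k|(S)\le C(\log r)^{-3c_0}\,Y(r^2).$$

Choose $I$ with $2^{3-I}\le c_0$ and use (5.7). ∎

## 6. Gluing estimate

This section proves Theorem 3.2. Let $j_0$ be the largest index with $\ell_{j_0+2}\le(\log r)^{c_0/10}$, and let $n$ be the smallest index with $\ell_{n-4}\ge(\log r)^4$. Set

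$$s=\ell_{j_0+2},\qquad D=\ell_{n+2},\qquad M=(\log r)^{1-c_0/2},\qquad L=r^5,\qquad\Lambda=Q(0,L).$$

Then $\ell_{j_0}\ge(\log r)^{1/K}$ and $D\le(\log r)^K$. A line is *long* if its diameter exceeds $R_n$, and *big* if its mass exceeds $\ell_{j_0}$.

Apply Theorem 3.1(c) with $j=n$ and radius $5r$ to a segment in direction $u$. The exceptional event contributes negligibly, by (2.1). Invariance under $\tau_u$ then gives

$$\mathbb E\,|q|(S_n\cap Q(0,5r))\le Kr(\log r)^{1-c_0}. \tag{6.1}$$

This is the only use of the period in this section.

### 6.1. Two copies with common lines

A line of $q$ is *shared* if at least one of the following holds:

- it is long;
- it meets $\mathcal T[1]$ or $\Lambda^c[2R_n]$;
- it is big and comes within distance $D$ of a long line.

Let $\kappa=\kappa(q)$ be the sum of the shared lines. Sample $\eta,\eta'$ conditionally independently given $\kappa$ and the exterior data of $\Lambda$. Each has law $\mathbb P$. We write $\mathbb Q$ for this coupling and consider the pair

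$$(\eta^1,\eta^2)=(\eta,\tau\eta').$$

Run the sieve for this pair through stage $n$. The forbidden set $F$ consists of $(\mathcal T\cup\operatorname{supp}\kappa)[3]$, the set $\Lambda^c[3R_n]$, and all big lines of either copy that come within $D+1$ of a long line of $\kappa$. Denote the frozen charges by $(k^1,k^2)$.

A line in a cluster fails the sharing rule, both in its own position and after translation by $\tau^{-1}$. Exchanging a cluster between the copies therefore changes neither $\kappa$ nor the sieve. A *class* consists of all pairs with the same exterior data off $\Lambda'=Q(0,L-2)$, the same frozen charges, and the same clusters up to exchange. Under the product of the two Gibbs laws, its conditional weight is proportional to $e^{-\beta\Phi(a)}$, with $\Phi$ given by (4.4) on $\Lambda'$.

Let $\mathcal G$ be the event that both $\eta$ and $\eta'$ are bounded by $\log r$ on $Q(0,2L)$ and satisfy Theorem 3.1(a),(b) at level $n$ for the cube $Q(0,r^{20})$. Then $\mathbb Q(\mathcal G)\to1$. Let $\mathcal L$ be the union of $\mathcal T$ and the long lines of $\kappa$. On $\mathcal G$, part (b) and Lemma 2.1 imply:

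$$\text{every frozen site of $\Lambda'$ is within distance $4D$ of }\mathcal L\cup\Lambda^c. \tag{6.2}$$

### 6.2. The gluing map

Let $\iota$ denote contraction with the coordinate vector defining $\tau$, so that $\tau-1=d\iota+\iota d$. Let $X,X'$ be the sums of the primitives of the unshared lines of $q,q'$. Then $\eta'-X'=\eta-X+d\phi$ with $\phi=0$ off $\Lambda$. Consequently,

$$\eta^2-\eta^1=2\pi\iota\kappa+\tau X'-X+d\chi,\qquad\chi=\tau\phi+\iota(\eta-X).$$

On $\mathcal G$ we have $|\chi|\le(\log r)^K$ near $\partial\Lambda'$. Subtract the primitives of the clusters and the interior gradient $d(\chi\mathbf 1_{\Lambda'})$. We obtain a representative $a=(a^1,a^2)$ with

$$a^2-a^1=b=\sum_\alpha b_\alpha+b_\partial .$$

Here each *piece* $b_\alpha$ is either a single edge of $2\pi\iota\kappa$ or, up to sign, the primitive of a frozen unshared line. By a fixed rule, it is assigned a frozen site $x_\alpha$ on that edge or line, and the least radius $\varrho_\alpha\ge1$ with $\operatorname{supp}b_\alpha\subset Q(x_\alpha,\varrho_\alpha)$. The sum includes only pieces with $x_\alpha\in Q(0,L/2)$, and $b_\partial$ is the rest.

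All these forms are closed on the blocks. By (6.2) and Theorem 3.1(a), on $\mathcal G$,

$$b_\partial=0\ \text{ on }Q(0,L/3),\qquad\|b_\partial\|\le L(\log r)^K. \tag{6.3}$$

Put $\omega_\alpha=\varrho_\alpha^3\|b_\alpha\|$. The *load* of a set $U\subset Q(0,L/2)$ is

$$\mathsf m(U)=|k^1|(U)+|k^2|(U)+\sum_{x_\alpha\in U}\omega_\alpha ,$$

and we extend $\mathsf m$ by zero outside $Q(0,L/2)$. For some $D_1$ with $D\le D_1\le(\log r)^K$, the same estimates give

$$\mathsf m(Q(x,R))\le D_1R^{11/10}\qquad(R\ge1)\quad\text{on }\mathcal G. \tag{6.4}$$

Set $D_2=D_1^{10}$.

For an integer $\rho\in[r,2r]$, let $b_{\rm in}$ be the sum of the pieces with $x_\alpha\in Q(0,\rho)$, and let $b_{\rm out}=b-b_{\rm in}$. The *gluing map* is

$$(\eta^1,\eta^2)\longmapsto(\hat\eta^1,\hat\eta^2)=(\eta^1+b_{\rm in},\ \eta^2-b_{\rm in}).$$

It preserves both cosets and changes no cluster. To estimate its cost, set

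$$\varphi(y,z)=\Phi\Big(\tfrac12(a+ga)+(yb_{\rm in}+zb_{\rm out})\big(-\tfrac12,\tfrac12\big)\Big).$$

The free energies before and after gluing are $\varphi(1,1)$ and $\varphi(-1,1)$. Exchange symmetry gives $\varphi(y,z)=\varphi(-y,-z)$, so

$$\varphi(1,1)-\varphi(-1,1)=\tfrac12\iint_{[-1,1]^2}\partial_y\partial_z\varphi\,dy\,dz .$$

Let $\mathsf c(\rho)=\beta|\varphi(1,1)-\varphi(-1,1)|$. By Corollary 4.4(a), (6.3) and (6.4), the contribution of $b_\partial$ to $\mathsf c(\rho)$ is at most $r^{11/10}L^{-2/5}(\log r)^K\le1$. Two pieces are separated by at most $|x_\alpha-x_{\alpha'}|$ values of $\rho$. Corollary 4.4(b) therefore gives, on $\mathcal G$,

$$\sum_{\rho=r}^{2r}\mathsf c(\rho)\le2r+K\Xi,\qquad\Xi=\sum_{x_\alpha\in Q(0,2r)}\ \sum_{\alpha'}\frac{\omega_\alpha\omega_{\alpha'}}{(1+|x_\alpha-x_{\alpha'}|)^{9/5}} . \tag{6.5}$$

### 6.3. Choice of the radius

Write $\partial=\partial Q(0,\rho)$. A class is *good for $\rho$* if:

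- **(G1)** $\mathsf c(\rho)\le M$, $\mathsf m(\partial[10s])\le M$ and $\mathsf m(\partial[3D_2])\le D_2^2$;
- **(G2)** every piece with $x_\alpha\in\partial[D_2]$ has $\varrho_\alpha\le s$;
- **(G3)** property (6.2) holds.

**Lemma 6.1.** *For uniform $\rho\in[r,2r]$, the $\mathbb Q$-probability that the class is good tends to one.*

*Proof.* Call $y$ *$j$-regular* for a configuration if Theorem 3.1(a),(b) hold at level $j$ for the cube $Q(y,\ell_{j+3})$. Call $x$ *regular* if every $y\in Q(x,D_2)$ is $j$-regular for both copies and all $j_0\le j\le n$.

*Regular sites.* If $y\in S_j$ is $j$-regular, part (b) supplies a line of mass greater than $\ell_{j+1}$ in the same component at stage $j+1$. Thus $y\in S_{j+1}$. It follows that $S_{j_0}=S_n$ within distance $D_2$ of a regular site.

Every big line lies in $S_{j_0}$. In this region it therefore lies in $S_n$, and by (b) it is shared. In particular, unshared lines there have mass at most $\ell_{j_0}$, and their pieces have radius at most $s$.

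Let $\mu$ be the sum of counting measure on $\mathcal T$ and the two measures $|q^i|(S_n(q^i)\cap\cdot)$. Within distance $D_2/2$ of a regular site of $Q(0,3r)$, Lemma 2.1 at level $j_0$ shows that every frozen site is within $\ell_{j_0+1}$ of $\operatorname{supp}\mu$. The load of such a site $y$ is at most $\ell_{j_0}^C+C\mu(\{y\})$. For sets $U$ in this region we obtain

$$\mathsf m(U)\le s\,\mu(U[s]). \tag{6.6}$$

Use (6.6) and Theorem 3.1(a) when $R\le D_2/2$, and (6.4) for larger $R$. For regular $x\in Q(0,3r)$, this gives

$$\mathsf m(Q(x,R))\le s^3R^{6/5}\qquad(R\ge1).$$

Let $N_*$ be the number of irregular frozen sites in $Q(0,3r)$. Dyadic summation now yields, on $\mathcal G$,

$$\mathsf m(Q(0,3r))\le s\,\mu(Q(0,4r))+D_1N_*,\qquad\Xi\le Ks^4\mu(Q(0,4r))+KD_1^2N_* . \tag{6.7}$$

*Irregular sites.* By (6.2), every site counted by $N_*$ is within $D_2$ of a point $y\in\mathcal L[2D_2]$ that fails to be $j$-regular for some $j$ and one of the copies. We count such points using only the marginal law of that copy.

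For $j\ge n-4$, Theorem 3.1 bounds their expected number in $Q(0,4r)$ by $Cr^3e^{-\log^2r}$.

Let $j<n-4$. If $y$ is within $2D_2+1$ of a long line, then

$$Q(y,3D_2)\setminus Q(y,2\ell_{j+3})$$

contains a connected set of more than $\ell_n$ charged plaquettes. This event is determined by the exterior data of $Q(y,\ell_{j+3})$. It also implies that $S_n$ meets $Q(y,3D_2)$. By (6.1), the expected number of $y\in Q(0,4r)$ for which it occurs is at most $r(\log r)^K$. The number of points near $\mathcal T$ obeys the same bound. The conditional estimate in Theorem 3.1 therefore gives

$$\mathbb E_{\mathbb Q}[N_*;\mathcal G]\le r(\log r)^K\exp(-\ell_{j_0}^{1/2})\le rD_2^{-10}. \tag{6.8}$$

By (6.1), $\mathbb E_{\mathbb Q}\,\mu(Q(0,4r))\le Kr(\log r)^{1-c_0}$. Since $s\le(\log r)^{c_0/10}$, Markov's inequality applied to (6.5) and (6.7) proves (G1) with probability tending to one. By (6.8), $\partial[D_2]$ contains no irregular frozen site with probability tending to one. This proves (G2), and (G3) holds on $\mathcal G$. ∎

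### 6.4. Recovering the original configuration

Fix $\rho$ and the exterior data of $\Lambda$, and consider only good classes. Let $\Sigma=\partial[5s]$, and write $(\hat k^1,\hat k^2)$ for the frozen charges after gluing. Since $db=2\pi(k^2-k^1)$, condition (G2) implies that, off $\partial[2s]$,

$$(\hat k^1,\hat k^2)=(k^2,k^1)\ \text{ inside }Q(0,\rho),\qquad(\hat k^1,\hat k^2)=(k^1,k^2)\ \text{ outside}. \tag{6.9}$$

The *record* $\sigma$ of the class is the restriction of $(\kappa,k^1,k^2,\hat k^1,\hat k^2)$ to $\Sigma$. By (G1) and (G2), its mass is at most $CM$.

**Lemma 6.2.**

*(a) Gluing is injective on the union of the good classes with given $(\kappa,\sigma)$.*

*(b) For each $i\in\{1,2\}$, a glued vortex configuration $\hat q^i$ is compatible with at most $e^{KM\log\log r}$ pairs $(\kappa,\sigma)$.*

*Proof.* (a) The record identifies the cluster lines that meet $\Sigma$: they are the lines of $\hat q^i$ with a plaquette in $\Sigma\setminus\operatorname{supp}\hat k^i$. Set them aside. In what remains, exchange the two copies on the inner side of $\Sigma$ and insert $(k^1,k^2)$ on $\Sigma$.

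By (6.9), this recovers every original line, with each frozen line in its original copy. The sieve depends only on $\kappa$ and the unlabelled collection of lines. We therefore recover $(k^1,k^2)$, then $b_{\rm in}$, and finally the original pair.

(b) We first show that $\hat q^1$ and $\sigma$ determine $\kappa$. Form the 2-form that equals $\hat q^1$ on the outer side of $\Sigma$, equals $\tau^{-1}\hat q^1$ on the inner side, and equals $\kappa$ on $\Sigma$. By (6.9), it consists of $\kappa$ and fragments of lines that fail the sharing rule. These fragments do not touch $\kappa$, and fragments of different lines do not touch each other. A fragment also fails the rule. Applying the rule to the connected components of this form thus returns $\kappa$. For $\hat q^2$, translate the outer side instead.

It remains to count records. Let $U(\hat q^i)$ be the set of sites of $\Sigma$ within distance $D_2$ of $\mathcal T$ or of a line of $\hat q^i$ with more than $\ell_n^5$ plaquettes. No cluster contains such a line. Hence $|U(\hat q^i)|\le(\log r)^K$ by (G1).

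The record is supported in $U(\hat q^i)$. Indeed, by (G3), each of its sites is within $4D+2$ of $\mathcal T$ or of a long line. In the second case, the long line contains a connected set of at least $R_n/2$ plaquettes within distance $5D$ of the site. Deleting the at most $CM$ of them that lie in $\Sigma$ leaves a connected piece with at least $R_n/(CM)>\ell_n^5$ plaquettes. This piece occurs in $\hat q^i$, possibly translated by one unit.

A record of mass at most $CM$ supported in $U(\hat q^i)$ has at most $e^{KM\log\log r}$ possible values. ∎

### 6.5. Proof of Theorem 3.2

By Lemma 6.1, for at least half of the radii the class is good with probability at least $1/2$. Fix such a radius. Let $\mathcal K$ be the set of pairs whose class is good and whose first vortex configuration lies in $\mathcal A$. Then $\mathbb Q(\mathcal K)\ge1/4$. All lines meeting $\mathcal T[1]$ are shared, so (6.9) shows that $\hat q^1\in\mathcal B$ throughout every class meeting $\mathcal K$.

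Condition on the exterior data of $\Lambda$. Let $P_1,P_2$ be the conditional laws of $\eta$ and $\tau\eta$, and let $\mathcal K_\kappa$ be the part of $\mathcal K$ with shared form $\kappa$. We have $(P_1\otimes P_2)(\mathcal K_\kappa)\le P_1(\kappa)^2$, and therefore

$$\mathbb Q(\mathcal K\mid\text{exterior data})=\sum_\kappa\frac{(P_1\otimes P_2)(\mathcal K_\kappa)}{P_1(\kappa)}\le\sum_\kappa\sqrt{(P_1\otimes P_2)(\mathcal K_\kappa)} .$$

Let $\mathcal B^i_{\kappa,\sigma}$ be the set of configurations $\hat q^i$ obtained from classes that meet $\mathcal K_\kappa$ and have record $\sigma$. By (G1), gluing changes the weight of each class by a factor at most $e^M$. Lemma 6.2(a) gives

$$(P_1\otimes P_2)(\mathcal K_\kappa)\le e^M\sum_\sigma P_1(\mathcal B^1_{\kappa,\sigma})\,P_2(\mathcal B^2_{\kappa,\sigma}).$$

By the Cauchy–Schwarz inequality and Lemma 6.2(b),

$$\mathbb Q(\mathcal K\mid\text{exterior data})\le e^{M/2}\Big(\sum_{\kappa,\sigma}P_1(\mathcal B^1_{\kappa,\sigma})\Big)^{1/2}\Big(\sum_{\kappa,\sigma}P_2(\mathcal B^2_{\kappa,\sigma})\Big)^{1/2}\le e^{KM\log\log r}\sqrt{P_1(\mathcal B)} .$$

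Average over the exterior data and use Jensen's inequality. For large $r$,

$$\mathbb P(\mathcal B)\ge\tfrac1{16}\,e^{-2KM\log\log r}\ge\exp\big(-(\log r)^{1-c_0/3}\big).$$

This proves Theorem 3.2 and completes the proof of Theorem 1.1. ∎
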